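\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\def\C{\mathbb C}
\def\E{\mathbb E}
\def\F{\mathbb F}
\def\PP{\mathbb P}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\B#1{\mathbf{#1}}
\def\cal#1{\mathcal{#1}}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\SO}{SO}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title{Prime points on cubic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the prime zeros of any non-singular cubic form in at least $41$ variables satisfy the local-global principle and the Hardy--Littlewood formula. The previous bound was $9216$. The proof rests on a restriction estimate, valid in every degree, in which a single use of Cauchy's inequality removes arbitrary weights from all the variables. By constructing rational lines with prescribed reductions, we also show that $25$ variables suffice for the local-global principle if the primes may have either sign.
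\end{abstract}

\maketitle

\section{Introduction}

A classical theorem of Birch \cite{Bir} provides an asymptotic formula for the number of integer zeros of a non-singular form of degree $d$ in more than $(d-1)2^d$ variables. The analogous problem in prime variables has proved much harder. For diagonal forms it is the Waring--Goldbach problem \cite{Hua}, and for non-singular quadratic forms Zhao \cite{Zhao} has shown that nine variables suffice. General forms were first treated by Cook and Magyar \cite{CM}. Yamagishi \cite{Yam} obtained a bound exponential in $d$, and Liu and Zhao \cite{LZ} reduced the number of variables to $d^24^{d+2}$. For cubic forms this is $9216$, whereas Birch needs $17$. Our first result closes most of this gap.

\begin{thm}\label{t:cubic}
Let $F\in\Z[x_1,\dots,x_n]$ be a non-singular cubic form in $n\ge41$ variables. Suppose that $F$ has a zero in positive real numbers, and a zero in $p$-adic units for every prime $p$. Then the solutions of $F(p_1,\dots,p_n)=0$ in primes are Zariski dense in the affine hypersurface $F=0$.
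\end{thm}

Both local conditions are clearly necessary. The theorem comes from an asymptotic formula that holds in every degree. For a form $F$ in $n$ variables write
\[
\rho(F)=n-\dim\{\B x\in\C^n:\nabla F(\B x)=\B 0\}.
\]
Fix a closed box $\cal B\subset(0,1]^n$ with non-empty interior, and for $u\in\Z$ put
\[
N_F(P;u)=\sum_{\substack{\B p\in P\cal B\\F(\B p)=u}}(\log p_1)\cdots(\log p_n),
\]
where $\B p$ runs over vectors of primes.

\begin{thm}\label{t:asymp}
Let $F\in\Z[x_1,\dots,x_n]$ be a form of degree $d\ge2$ with $\rho(F)>(2d-1)2^d$. Then for every $A>0$ one has, uniformly in $u$,
\[
N_F(P;u)=\mathfrak S(u)\,\mathfrak J(uP^{-d})\,P^{n-d}+O\big(P^{n-d}(\log P)^{-A}\big).
\]
The singular series and singular integral, defined in \eqref{eq:SJ}, converge absolutely. One has $\mathfrak S(u)>0$ if $F=u$ has a non-singular solution in $p$-adic units for every $p$, and $\mathfrak J(\mu)>0$ if $F=\mu$ has a non-singular solution in the interior of $\cal B$.
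\end{thm}

The number of variables is thus about twice that in Birch's theorem. About the primes we need only the Siegel--Walfisz theorem and a classical estimate of Vinogradov and Hua. The main work goes into the following estimate, in which the weights are arbitrary. As usual, $e(z)=e^{2\pi iz}$.

\begin{thm}\label{t:restr}
Let $F\in\Z[x_1,\dots,x_n]$ be a non-zero form of degree $d\ge2$, and put $\kappa=(2d-1)2^d/\rho(F)$. Let $P\ge1$, let $f_1,\dots,f_n:\Z\to\C$ be supported in $[-P,P]$ with $\sum_x|f_i(x)|^2\le P$, and set
\[
S(\alpha)=\sum_{\B x\in\Z^n}f_1(x_1)\cdots f_n(x_n)\,e(\alpha F(\B x)).
\]
Then for all $\lambda>0$ one has
\begin{equation}\label{eq:large}
\meas\{\alpha\in[0,1]:|S(\alpha)|\ge\lambda P^n\}\ll_F P^{-d}\lambda^{-\kappa}.
\end{equation}
In particular, $\int_0^1|S(\alpha)|^s\,d\alpha\ll_{F,s}P^{ns-d}$ for every $s>\kappa$.
\end{thm}

The point is that $s$ may be smaller than $1$, so that a very weak pointwise bound disposes of the minor arcs. Earlier treatments divide the variables into blocks and distinguish cases according to the ranks of the resulting pieces of $F$. We make no such distinction. We multiply together the values of $S$ at many points where it is large. The weight in the resulting sum is unchanged if the copies of each variable are permuted, independently for the $n$ variables. We average the phase over these permutations and then remove the weight by Cauchy's inequality. Symmetrisation of this kind is familiar from the study of product states in quantum information theory (see Harrow and Montanaro \cite{HM}), and the idea of comparing the large values of an exponential sum with one another is central to the work of Rydin Myerson \cite{RM}.\smallskip

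There is a second route to prime points, which passes through rational lines. Br\"udern, Dietmann, Liu and Wooley \cite{BDLW} observed that the work of Green and Tao can be applied on such a line. In this way Brandes and Dietmann \cite[Corollary 1.2]{BD} showed that, for a non-singular cubic form in at least $31$ variables, the equation $F(c_1p_1,\dots,c_np_n)=0$ has infinitely many non-trivial prime solutions for some integers $c_i$. Their argument gives no control over the $c_i$. We show that one may take $c_i=\pm1$ whenever the local conditions allow it, and that fewer variables suffice.

\begin{thm}\label{t:lines}
Let $F\in\Z[x_1,\dots,x_n]$ be a non-singular cubic form in $n\ge25$ variables, and let $L_1,\dots,L_t\in\Z[x_1,\dots,x_n]$ be non-zero, pairwise non-proportional linear forms. Suppose that for every prime $p$ there is $\B x\in\Z_p^n$ with $F(\B x)=0$ and $p\nmid L_1(\B x)\cdots L_t(\B x)$. Then the integer zeros of $F$ at which $|L_1|,\dots,|L_t|$ are all prime are Zariski dense in the affine hypersurface $F=0$.
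\end{thm}

Here $t$ is arbitrary, and the conclusion is of the type proposed by Bourgain, Gamburd and Sarnak \cite{BGS}. Signs cannot be avoided in an argument using lines: no real line on the hypersurface $x_1^3+\dots+x_{n-1}^3=x_n^3$ meets the positive orthant. We do not expect either $41$ or $25$ to be best possible, and we do not lower the number of variables needed for the mere existence of a rational line (see Browning, Chan and Rome \cite{BCR}, who require $23$).

\section{Weyl differencing in many variables}\label{s:weyl}

We shall apply Weyl's method to forms in $N$ variables, where $N$ is as large as a power of $P$. All constants must therefore be of the shape $C^N$. The usual proof of Davenport's shrinking lemma \cite[Lemma 12.6]{Dav} does not give this, so we begin with a version for Gaussian weights. The rotation in its proof is of a type used by Regev and Stephens-Davidowitz \cite{RS}.

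Throughout, $|\cdot|$ is the Euclidean norm. For a real symmetric $N\times N$ matrix $M$ put
\[
\Theta(X,Y)=\sum_{\B h,\B m\in\Z^N}\exp\big(-\pi X^{-2}|\B h|^2-\pi Y^2|M\B h-\B m|^2\big).
\]

\begin{lem}\label{l:shrink}
If $0<T\le\min(X,Y)$, then $\Theta(X,Y)\le(3X/T)^N\,\Theta(T,XY/T)$.
\end{lem}

\begin{proof}
Let $\Lambda\subset\R^{2N}$ be the lattice of points $((XY)^{-1/2}\B h,(XY)^{1/2}(M\B h-\B m))$, and put
\[
\theta(t)=\sum_{\B v\in\Lambda}e^{-\pi t|\B v|^2},\qquad\phi(t)=t^{N/2}\theta(t).
\]
As $M$ is symmetric, the standard symplectic form is integral and unimodular on $\Lambda$. Hence $\Lambda$ is isometric to its dual, and Poisson summation gives $\phi(t)=\phi(1/t)$. Since $\theta(t)$ decreases and $t^N\theta(t)=\theta(1/t)$ increases, changing $t$ by a factor of at most $3$ changes $\phi(t)$ by a factor of at most $3^{N/2}$.

Let $k=z^2+1$ with $z\in\Z$. If $\B a,\B b\in\Lambda$ and $\B c=\B a+z\B b$, then
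\[
|\B a|^2+|\B b|^2=k^{-1}|\B c|^2+k\,|\B b-z\B c/k|^2.
\]
By Poisson summation, a Gaussian sum over a translate of $\Lambda$ is at most the corresponding sum over $\Lambda$. Summing first over $\B b$ and then over $\B c$, we find that $\theta(t)^2\le\theta(t/k)\theta(tk)$. Every real $k\ge1$ is within a factor $3$ of a number $z^2+1$, so
\begin{equation}\label{eq:convex}
\phi(t)^2\le3^N\phi(t/k)\phi(tk)\qquad(t>0,\ k\ge1).
\end{equation}

Put $t_1=XY/T^2$, and let $t_0$ maximise $\phi$ on $[1/t_1,t_1]$. By symmetry we may assume that $t_0\ge1$. Then $t_0^2/t_1$ lies in the same interval, and \eqref{eq:convex} with $t=t_0$ and $k=t_1/t_0$ gives $\phi(t_0)\le3^N\phi(t_1)$. The hypothesis on $T$ ensures that $Y/X\in[1/t_1,t_1]$, whence $\phi(Y/X)\le3^N\phi(t_1)$. This is the assertion, because $\theta(Y/X)=\Theta(X,Y)$ and $\theta(t_1)=\Theta(T,XY/T)$.
\end{proof}

For a real form $G$ of degree $d$ in $N$ variables, let $\Gamma^G$ be the symmetric multilinear form with $\Gamma^G(\B x,\dots,\B x)=d!\,G(\B x)$. For a tuple $\B h=(\B h^1,\dots,\B h^{d-1})$ write $\Gamma_j^G(\B h)=\Gamma^G(\B h^1,\dots,\B h^{d-1},\B e_j)$. Put
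\[
W(G)=P^{-N}\sum_{\B x\in\Z^N}e^{-\pi|\B x|^2/P^2}e(G(\B x)).
\]
Given a parameter $T$ with $1\le T\le2^{-d}P$, we always write
\begin{equation}\label{eq:UY}
U=T^{d-1},\qquad Y=\frac{P^d}{2U},\qquad\vartheta(\xi)=\sum_{m\in\Z}e^{-\pi Y^2(\xi-m)^2}.
\end{equation}
Note that $Y\ge1$, so that $\vartheta(\xi)\le2$.

\begin{lem}\label{l:weyl}
There is a constant $C$, depending only on $d$, such that
\[
|W(G)|^{2^{d-1}}\le C^NT^{-(d-1)N}\sum_{\B h\in\Z^{(d-1)N}}e^{-\pi|\B h|^2/T^2}\prod_{j=1}^N\vartheta\big(\Gamma_j^G(\B h)\big).
\]
\end{lem}

\begin{proof}
For $a\ge1$, $\B c\in\R^N$ and a real polynomial $g$, put
\[
W(a,\B c,g)=P^{-N}\sum_{\B x\in\Z^N}e^{-\pi a|\B x+\B c|^2/P^2}e(g(\B x)).
\]
With $\Delta_{\B k}g(\B x)=g(\B x+\B k)-g(\B x)$, the parallelogram law gives
\[
|W(a,\B c,g)|^2=P^{-N}\sum_{\B k\in\Z^N}e^{-\pi a|\B k|^2/(2P^2)}\,W(2a,\B c+\tfrac12\B k,\Delta_{\B k}g).
\]
The weight attached to $\B k$ is at most $P^{-N}e^{-\pi|\B k|^2/(2P)^2}$, and these majorants have sum at most $3^N$. We use this identity $d-1$ times, together with H\"older's inequality. The final phase is $\sum_j\Gamma_j^G(\B h)x_j$ plus a constant, and we apply Poisson summation to the sum over $\B x$. This bounds $|W(G)|^{2^{d-1}}$ by $C^NP^{-(d-1)N}$ times
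\[
\sum_{\B h}\sum_{\B m\in\Z^N}\exp\Big(-\frac{\pi|\B h|^2}{(2P)^2}-\pi(2^{-d}P)^2\sum_j\big(\Gamma_j^G(\B h)-m_j\big)^2\Big).
\]
When all but one of the vectors $\B h^l$ are fixed, the vector $(\Gamma_j^G(\B h))_j$ equals $M\B h^l$ with $M$ symmetric. We apply Lemma~\ref{l:shrink} with $X=2P$ to each $\B h^l$ in turn. Each application costs a factor $(6P/T)^N$ and multiplies the second parameter by $2P/T$. The final value of that parameter is $2^{-d}P(2P/T)^{d-1}=Y$.
\end{proof}

The geometry of $F$ enters only through the next lemma, a variant of \cite[Lemma 3.3]{Bir}. We abbreviate $\Gamma_i^F$ to $\Gamma_i$ and $\rho(F)$ to $\rho$.

\begin{lem}\label{l:geom}
For $T\ge1$ one has
\[
\sum_{\B h\in\Z^{(d-1)n}}e^{-\pi|\B h|^2/(4T^2)}\prod_{i=1}^n\big(1_{\Gamma_i(\B h)=0}+T^{-1}\big)\ll_FT^{(d-1)n-\rho}.
\]
\end{lem}

\begin{proof}
For $I\subseteq\{1,\dots,n\}$, let $V_I$ be the affine cone on which $\Gamma_i$ vanishes for all $i\in I$. Impose the remaining $n-|I|$ equations $\Gamma_i=0$, and also the $(d-2)n$ equations $\B h^1=\dots=\B h^{d-1}$. The result is a copy of $\{\nabla F=\B0\}$. All these equations are homogeneous, so
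\[
\dim V_I\le(d-1)n-\rho+(n-|I|).
\]
For $H\ge1$ there are $O(H^{\dim V_I})$ integer points on $V_I$ of norm at most $H$. The lemma follows on expanding the product.
\end{proof}

\section{Large values of weighted exponential sums}\label{s:large}

In this section we prove Theorem~\ref{t:restr}. Implied constants, and constants denoted by $C$, depend only on $F$. Since $S(\alpha)\ll P^n$, we may assume that $\lambda\ll1$. For the same reason, the moment estimate follows from \eqref{eq:large} by summing over dyadic $\lambda$.

Let $\cal A$ be a maximal $P^{-d}$-separated subset of $\{\alpha\in\R/\Z:|S(\alpha)|\ge\lambda P^n\}$. It suffices to show that $|\cal A|\ll\lambda^{-\kappa}$. Put
\[
T=2^{-d}|\cal A|^{1/(2d-1)}.
\]
Then $T\le2^{-d}P$, as $|\cal A|\le P^d$. There is nothing to prove if $T<1$, so we assume that $T\ge1$ and adopt the notation \eqref{eq:UY}. Our aim is the bound
\begin{equation}\label{eq:aim}
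\lambda^{2^d}\ll T^{-\rho}.
\end{equation}

We first show that few elements of $\cal A$ have a small multiple near a given point. Write $\omega(m)=(1+|m|/U)^3$ and
\[
K(\beta,\alpha)=\sum_{m\ne0}\omega(m)^{-1}\vartheta(\beta-m\alpha).
\]

\begin{lem}\label{l:select}
There are $\alpha_1,\dots,\alpha_R\in\cal A$, with $R\ge1$, such that for all $1\le r\le R$ and all integers $m\ne0$ one has
\[
\vartheta(m\alpha_r)+\frac1R\sum_{s=1}^RK(m\alpha_r,\alpha_s)\ll\frac{\omega(m)}T.
\]
\end{lem}

\begin{proof}
For $m\ne0$, the function $\alpha\mapsto\vartheta(\beta-m\alpha)$ on $\R/\Z$ is a sum of $|m|$ periodised Gaussians of width $(|m|Y)^{-1}$. Since $\cal A$ is $P^{-d}$-separated,
\[
\sum_{\alpha\in\cal A}\vartheta(\beta-m\alpha)\ll|m|\Big(1+\frac{P^d}{|m|Y}\Big)\ll|m|+U.
\]
Hence, uniformly in $\beta$,
\begin{equation}\label{eq:K}
\sum_{\alpha\in\cal A}K(\beta,\alpha)\ll U^2\ll|\cal A|/T.
\end{equation}
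Taking $\beta=0$, we see that at least half of the elements of $\cal A$ satisfy $K(0,\alpha)\ll1/T$. Let these be $\alpha_1,\dots,\alpha_R$. The first term in the lemma is at most $\omega(m)K(0,\alpha_r)$, and the second is $O(1/T)$ by \eqref{eq:K}.
\end{proof}

We now come to the symmetrisation. Let $\B X=(x_{r,i})$ be an $R\times n$ matrix with rows $\B x_1,\dots,\B x_R$. For an $n$-tuple $\tau=(\tau_1,\dots,\tau_n)$ of permutations of $\{1,\dots,R\}$, let $\B X^\tau$ be the matrix with $(s,i)$-entry $x_{\tau_i(s),i}$, and denote its rows by $\B x_s^\tau$. Regarding the $\alpha_r$ as real numbers, define forms of degree $d$ in $Rn$ variables by
\[
G(\B X)=\sum_{r=1}^R\alpha_rF(\B x_r),\qquad G_\tau(\B X)=G(\B X)-G(\B X^\tau).
\]
We write $\E_\tau$ for the average over all $(R!)^n$ tuples $\tau$.

\begin{lem}\label{l:symm}
One has $\lambda^{2R}\le C^R\,\E_\tau|W(G_\tau)|$.
\end{lem}

\begin{proof}
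Put $f(\B X)=\prod_{r,i}f_i(x_{r,i})$ and $\gamma(\B X)=e^{-\pi|\B X|^2/P^2}$. Both functions are invariant under $\B X\mapsto\B X^\tau$. Therefore
\[
\prod_{r=1}^RS(\alpha_r)=\sum_{\B X}f(\B X)e(G(\B X))=\sum_{\B X}f(\B X)\,\E_\tau e(G(\B X^\tau)).
\]
By Cauchy's inequality,
\[
(\lambda P^n)^{2R}\le\Big(\sum_{\B X}\frac{|f(\B X)|^2}{\gamma(\B X)}\Big)\Big(\sum_{\B X}\gamma(\B X)\,\big|\E_\tau e(G(\B X^\tau))\big|^2\Big).
\]
The first factor is at most $(e^\pi P)^{Rn}$. In the second we expand the square. As the maps $\B X\mapsto\B X^\tau$ form a group preserving $\gamma$, a change of variables shows that this factor equals $P^{Rn}\,\E_\tau W(G_\tau)$.
\end{proof}

\begin{lem}\label{l:average}
One has $\E_\tau|W(G_\tau)|^{2^{d-1}}\le(CT^{-\rho})^R$.
\end{lem}

\begin{proof}
We apply Lemma~\ref{l:weyl} with $N=Rn$. The variable $\B h$ is now a $(d-1)$-tuple of integral $R\times n$ matrices. Let $\B h_r\in\Z^{(d-1)n}$ be the tuple of their $r$-th rows, and let $\B h_s^\tau$ be the tuple of their $s$-th rows after $\tau$ has been applied. The variable $x_{r,i}$ lies in row $s=\tau_i^{-1}(r)$ of $\B X^\tau$, and so
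\[
\Gamma_{(r,i)}^{G_\tau}(\B h)=\alpha_r\Gamma_i(\B h_r)-\alpha_s\Gamma_i(\B h_s^\tau).
\]

Since $\Gamma_i(\B k)\ll|\B k|^{d-1}$, we have
\begin{equation}\label{eq:tail}
\prod_{i=1}^n\omega(\Gamma_i(\B k))\ll e^{\pi|\B k|^2/(4T^2)}\qquad(\B k\in\Z^{(d-1)n}).
\end{equation}
Applying this to each $\B h_s^\tau$, and noting that $\sum_s|\B h_s^\tau|^2=|\B h|^2$, we obtain
\[
e^{-\pi|\B h|^2/T^2}\le C^Re^{-\pi|\B h|^2/(2T^2)}\prod_{s,i}\omega(\Gamma_i(\B h_s^\tau))^{-1}.
\]
Now define
\[
a_{r,s}(0)=2,\qquad a_{r,s}(m)=\vartheta(m\alpha_r)+K(m\alpha_r,\alpha_s)\quad(m\ne0).
\]
For all integers $m$ and $m'$ we then have
\[
\omega(m')^{-1}\vartheta(m\alpha_r-m'\alpha_s)\le a_{r,s}(m).
\]
We use this with $m=\Gamma_i(\B h_r)$ and $m'=\Gamma_i(\B h_s^\tau)$. Lemma~\ref{l:weyl} then yields
\begin{equation}\label{eq:decoupled}
|W(G_\tau)|^{2^{d-1}}\le\frac{C^R}{T^{(d-1)Rn}}\sum_{\B h}e^{-\pi|\B h|^2/(2T^2)}\prod_{i=1}^n\prod_{r=1}^Ra_{r,\tau_i^{-1}(r)}(\Gamma_i(\B h_r)).
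\end{equation}

The permuted rows $\B h_s^\tau$ no longer appear, so for fixed $\B h$ we can average over each $\tau_i$ separately. If $(b_{r,s})$ is a non-negative $R\times R$ matrix and $\nu$ runs over all permutations, then
\[
\frac1{R!}\sum_\nu\prod_rb_{r,\nu(r)}\le\frac1{R!}\prod_r\sum_sb_{r,s}\le e^R\prod_r\Big(\frac1R\sum_sb_{r,s}\Big).
\]
Moreover, Lemma~\ref{l:select} gives
\[
\frac1R\sum_sa_{r,s}(m)\ll\omega(m)\big(1_{m=0}+T^{-1}\big).
\]
After these bounds have been inserted into the average of \eqref{eq:decoupled}, the sum over $\B h$ factors over the rows. Using \eqref{eq:tail} once more to absorb $\omega$, we find that $\E_\tau|W(G_\tau)|^{2^{d-1}}$ is at most
\[
\bigg(CT^{-(d-1)n}\sum_{\B k\in\Z^{(d-1)n}}e^{-\pi|\B k|^2/(4T^2)}\prod_{i=1}^n\big(1_{\Gamma_i(\B k)=0}+T^{-1}\big)\bigg)^R.
\]
The result now follows from Lemma~\ref{l:geom}.
\end{proof}

By Lemmata \ref{l:symm} and \ref{l:average} and H\"older's inequality, we have $\lambda^{2^dR}\le(CT^{-\rho})^R$. Taking $R$-th roots gives \eqref{eq:aim}, whence $|\cal A|\ll T^{2d-1}\ll\lambda^{-\kappa}$. This proves Theorem~\ref{t:restr}.

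\section{The asymptotic formula}\label{s:asymp}

Let $F$ be as in Theorem~\ref{t:asymp}, let $P$ be large, and write $L=\log P$. From now on
\[
S(\alpha)=\sum_{\B p\in P\cal B}(\log p_1)\cdots(\log p_n)\,e(\alpha F(\B p)),
\]
so that $N_F(P;u)=\int_0^1S(\alpha)e(-\alpha u)\,d\alpha$. Let $\mathfrak M(Q)\subset\R/\Z$ be the union of the arcs $|\alpha-a/q|\le QP^{-d}$ with $q\le Q$ and $(a,q)=1$, and let $\mathfrak m(Q)$ be its complement. With $\|\cdot\|$ denoting the distance to the nearest integer, we have
\begin{equation}\label{eq:minor}
\|m\alpha\|>QP^{-d}\qquad(\alpha\in\mathfrak m(Q),\ 0<|m|\le Q).
\end{equation}

\begin{lem}\label{l:sup}
Let $A>0$ and $Q=L^B$, where $B$ is sufficiently large in terms of $A$ and $F$. Then $S(\alpha)\ll P^nL^{-A}$ for $\alpha\in\mathfrak m(Q)$.
\end{lem}

\begin{proof}
We may assume that $x_1$ occurs in $F$. Let $c$ be the coefficient of $x_1^d$.

Suppose first that $c\ne0$. We use the following estimate \cite[Theorem 10]{Hua}. If $\sigma$ is large in terms of $A$ and $d$, and $g$ is a real polynomial of degree $d$ whose leading coefficient is a reduced fraction with denominator in $((\log Z)^\sigma,Z^d(\log Z)^{-\sigma}]$, then $\sum_{p\le Z}e(g(p))\ll Z(\log Z)^{-A-1}$, uniformly in $g$. By Dirichlet's theorem there is a reduced fraction $a/q$ with
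\[
q\le P^dL^{-\sigma-1}\qquad\text{and}\qquad|qc\alpha-a|\le L^{\sigma+1}P^{-d}.
\]
If $B\ge\sigma+2$, then \eqref{eq:minor} forces $q>L^{\sigma+1}$, and hence $|c\alpha-a/q|\le P^{-d}$. We fix $p_2,\dots,p_n$ and apply the estimate to the sum over $p_1$, removing the factor $(\log p_1)\,e((c\alpha-a/q)p_1^d)$ by partial summation. This gives the required bound.

Suppose next that $c=0$, and write $\B x=(x_1,\B x')$. Then the form
\[
F^*=F(x_1,\B x')-F(y_1,\B x')-F(x_1,\B y')+F(y_1,\B y')
\]
in $2n$ variables is not zero. Two applications of Cauchy's inequality, with Gaussian majorants, give
\[
|S(\alpha)|^4\ll P^{4n}L^{2n}|W(\alpha F^*)|.
\]
We apply Lemma~\ref{l:weyl} with $T=Q^{1/(2d)}$. We retain one factor $\vartheta(\alpha\Gamma_j^{F^*}(\B h))$ for which $\Gamma_j^{F^*}$ is not identically zero, and bound the others by $2$. The tuples with $\Gamma_j^{F^*}(\B h)=0$ contribute $O(1/T)$. If $0<|\Gamma_j^{F^*}(\B h)|\le Q$, then $Y\|\alpha\Gamma_j^{F^*}(\B h)\|\ge\frac12Q^{1/2}$ by \eqref{eq:minor}. All other tuples have $|\B h|\gg T^2$. The last two classes are therefore negligible, and $|W(\alpha F^*)|^{2^{d-1}}\ll1/T$. This suffices when $B$ is large.
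\end{proof}

By hypothesis $\kappa<1$, so we can fix $s\in(\kappa,1)$. Since $\sum_{p\le P}(\log p)^2\ll PL$, Theorem~\ref{t:restr} gives
\[
\int_0^1|S(\alpha)|^s\,d\alpha\ll L^{ns/2}P^{ns-d}.
\]
We bound $|S(\alpha)|^{1-s}$ by Lemma~\ref{l:sup}. Thus for every $A>0$ there is $B(A)>0$ such that
\begin{equation}\label{eq:L1}
\int_{\mathfrak m(L^B)}|S(\alpha)|\,d\alpha\ll P^{n-d}L^{-A}\qquad(B\ge B(A)).
\end{equation}

We turn to the major arcs. With $\varphi$ denoting Euler's function, put
\[
S_q(a)=\varphi(q)^{-n}\sum_{\B x\in((\Z/q\Z)^\times)^n}e(aF(\B x)/q),\qquad I(\beta)=\int_{\cal B}e(\beta F(\B x))\,d\B x.
\]
Let $Q=L^B$ with $B$ fixed. For $q\le2Q$ and $|\beta|\le2Q$, the Siegel--Walfisz theorem and partial summation give
\begin{equation}\label{eq:SW}
S(a/q+\beta P^{-d})=P^nS_q(a)I(\beta)+O(P^ne^{-\eta\sqrt L})
\end{equation}
for some $\eta>0$. Define
\begin{equation}\label{eq:SJ}
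\mathfrak S(u)=\sum_{q=1}^\infty\sum_{\substack{a\bmod q\\(a,q)=1}}S_q(a)e(-au/q),\qquad\mathfrak J(\mu)=\int_\R I(\beta)e(-\beta\mu)\,d\beta.
\end{equation}

The convergence of both can be read off from \eqref{eq:L1}. Given a large number $Q$, define $P$ by $Q=L^{B(1)}$. Choose $0<\beta_0<1$ such that $|I(\beta)|\gg1$ for $|\beta|\le\beta_0$. The arcs $|\alpha-a/q|\le\beta_0P^{-d}$ with $Q<q\le2Q$ and $(a,q)=1$ are disjoint and lie in $\mathfrak m(Q)$, as does the set $QP^{-d}<|\alpha|\le2QP^{-d}$. It follows from \eqref{eq:L1} and \eqref{eq:SW} that
\[
\sum_{Q<q\le2Q}\sum_{(a,q)=1}|S_q(a)|+\int_{Q<|\beta|\le2Q}|I(\beta)|\,d\beta\ll Q^{-1/B(1)}.
\]
Hence both expressions in \eqref{eq:SJ} converge absolutely, and their tails beyond $Q$ are $O(Q^{-1/B(1)})$.

Now take $B\ge\max(B(A),AB(1))$, integrate \eqref{eq:SW} against $e(-\alpha u)$ over $\mathfrak M(L^B)$, and use \eqref{eq:L1}. This gives the asymptotic formula in Theorem~\ref{t:asymp}.

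The positivity statements follow in the usual way. The series $\mathfrak S(u)$ is the absolutely convergent product of the densities
\[
\lim_{k\to\infty}p^k\varphi(p^k)^{-n}\,\#\{\B x\in((\Z/p^k\Z)^\times)^n:F(\B x)\equiv u\bmod p^k\},
\]
and by Hensel's lemma these are positive under the stated hypothesis. By Fourier inversion, $\mathfrak J$ is the continuous density of the image under $F$ of Lebesgue measure on $\cal B$. By the implicit function theorem, it is positive at the image of any interior point at which $\nabla F\ne\B0$. This completes the proof of Theorem~\ref{t:asymp}.\smallskip

To deduce Theorem~\ref{t:cubic}, note that there $\rho(F)=n>40$. Applying Theorem~\ref{t:asymp} to small boxes, we see that every zero of $F$ in $(0,1)^n$ is a limit of points $\B p/P$ with $F(\B p)=0$ and $P\to\infty$. Suppose that a polynomial not divisible by $F$ vanishes at all prime zeros. After subtracting a multiple of $F$, we may assume that its leading form is not divisible by $F$. That leading form vanishes at all zeros of $F$ in $(0,1)^n$. This is impossible, because these zeros form a non-empty open set of smooth real points, and so are Zariski dense in the irreducible hypersurface $F=0$.

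\section{Prime points on rational lines}\label{s:lines}

It remains to prove Theorem~\ref{t:lines}. Let $\cal V\subset\PP^{n-1}$ be the hypersurface $F=0$, where $n\ge25$. For the moment we work over any field of characteristic different from $2$ and $3$ over which $\cal V$ is smooth.

A linear section of $\cal V$ of codimension $k$ has a singular locus of dimension at most $k-1$. Indeed, on that locus $\nabla F$ lies in a fixed space of dimension $k$, so $k$ further equations force $\nabla F=\B0$.

For $\B x\in\cal V$, let $E$ be a complement of $\B x$ in the hyperplane $\{\B y:\nabla F(\B x)\cdot\B y=0\}$. Then $\dim E=n-2$, and
\[
F(s\B x+\B y)=s\,q(\B y)+c(\B y)\qquad(\B y\in E)
\]
with $q$ quadratic and $c$ cubic. The lines on $\cal V$ through $\B x$ are parametrised by the scheme $\cal Z_{\B x}\subset\PP(E)$ given by $q=c=0$. The quadratic form defined by the Hessian matrix $H_{\B x}$ is the orthogonal sum of $2q$ and a hyperbolic plane. For real $\B x$, let $\sigma(H_{\B x})$ be the smaller of the numbers of positive and negative eigenvalues of $H_{\B x}$.

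\begin{lem}\label{l:integral}
If $\rk H_{\B x}\ge6$, then $\cal Z_{\B x}$ is a geometrically integral complete intersection of dimension $n-5$, and it lies in no hyperplane of $\PP(E)$.
\end{lem}

\begin{proof}
The tangent section $sq+c=0$ has only finitely many singular points, so it is irreducible and $q\nmid c$. Since $\rk q\ge4$, it follows that $\cal Z_{\B x}$ is a complete intersection. Let $\B y$ be a singular point of $\cal Z_{\B x}$. Either $\B y$ lies in the vertex of $q=0$, which has dimension at most $n-7$, or $\nabla c(\B y)=\mu\nabla q(\B y)$ for some $\mu$. In the latter case $\B y-\mu\B x$ is a singular point of the tangent section. Thus $\cal Z_{\B x}$ is geometrically regular in codimension one. Being a complete intersection of positive dimension, it is geometrically normal and connected, and hence geometrically integral. Its ideal $(q,c)$ contains no linear form.
\end{proof}

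The next lemma follows Wooley \cite{W} in solving the cubic equation on a linear space inside the quadric. The use of Kleiman's theorem to keep the cubic non-singular is due to Browning, Chan and Rome \cite[Section 3]{BCR}.

\begin{lem}\label{l:approx}
Let $\B x\in\cal V(\Q)$. Suppose that $q$ is non-singular, that $\cal Z_{\B x}$ is smooth, and that $\sigma(H_{\B x})\ge11$. Then $\cal Z_{\B x}(\Q)$ is dense in $\prod_{p\in\Sigma}\cal Z_{\B x}(\Q_p)$ for every finite non-empty set $\Sigma$ of primes.
\end{lem}

\begin{proof}
The form $q$ has at least $23$ variables and real Witt index at least $10$. By Meyer's theorem we can split off ten hyperbolic planes over $\Q$, so $q$ vanishes on a rational subspace $V$ of dimension $10$.

Let $\B y_p\in\cal Z_{\B x}(\Q_p)$ be given for $p\in\Sigma$. The orthogonal complement of $\B y_p$ is spanned by isotropic vectors, and $\nabla c(\B y_p)$ is not proportional to $\nabla q(\B y_p)$. Hence there is an isotropic vector $\B z_p$, orthogonal to $\B y_p$, with $\nabla c(\B y_p)\cdot\B z_p\ne0$. By Witt's theorem, and since $\dim E>20$, there is $g_p\in\SO(q)(\Q_p)$ such that $g_pV$ contains $\B y_p$ and $\B z_p$. Thus $\B y_p$ is a non-singular zero of $c$ on $g_pV$, and for all $g$ close to $g_p$ the form $c$ has a zero on $gV$ close to $\B y_p$.

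The group $\SO(q)$ acts transitively on the quadric. By Kleiman's transversality theorem, $c|_{gV}$ is therefore non-singular for all $g$ in a dense Zariski open set. As $\SO(q)$ is a rational variety, it satisfies weak approximation. We can thus find $g\in\SO(q)(\Q)$ in this open set and close to every $g_p$.

In suitable coordinates, $c|_{gV}$ is a non-singular integral cubic form $c_0$ in ten variables. We have to approximate given primitive $p$-adic zeros of $c_0$ for $p\in\Sigma$. Let $M$ be a large power of $\prod_{p\in\Sigma}p$, and choose $\B b\in\Z^{10}$ congruent to these zeros modulo $M$. The polynomial $c_0(\B b+M\B z)$ has a non-singular zero in $\Z_p^{10}$ for every $p$; for $p\notin\Sigma$ this is because cubic forms in ten variables have non-trivial $p$-adic zeros. Browning and Heath-Brown \cite{BHB} have shown that an integral cubic polynomial in at least ten variables has an integer zero, provided that its cubic part is non-singular and it has a zero in every $\Z_p$. This supplies the required point.
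\end{proof}

We can now prove Theorem~\ref{t:lines}. Call a point of $\cal V(\Q_p)$ \emph{admissible} if all $L_j$ take unit values at a primitive representative. We will construct a rational line that has an admissible point for every $p$.

Let $\cal U\subset\cal V$ be the open set on which $q$ is non-singular, $\cal Z_{\B x}$ is smooth, no $L_j$ vanishes, and $\nabla F(\B x)$ is not a linear combination of at most two of the $L_j$. It is non-empty. For the first two conditions this is \cite[Lemma 3.1]{BCR}, and for the last it follows from the finiteness of the Gauss map. By \cite[Lemma 2.2]{BD}, there is $\boldsymbol\xi\in\cal V(\R)$ with $\sigma(H_{\boldsymbol\xi})\ge\lfloor(n-2)/2\rfloor\ge11$. This is an open condition, so we can fix a non-empty open set $\Omega\subset\cal U(\R)$ on which $\sigma(H_{\B x})\ge11$.

Let $\cal E\subset\cal V$ be the closed subscheme, defined over $\Z$, on which $\rk H_{\B x}\le5$ or $\nabla F(\B x)$ is proportional to some $L_j$. By \cite[Lemma 2]{HB}, the affine variety $\rk H_{\B x}\le5$ has dimension at most $5$, so $\dim\cal E_\Q\le4$. Let $\cal S$ be a finite set of primes containing those at which $\cal V$ has bad reduction or some $L_j$ vanishes identically, and all primes below a sufficiently large bound depending on $n$ and $t$.

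The base point must stay away from $\cal E$ modulo almost every prime. To achieve this, we choose a rational subspace $\Pi\subset\Q^n$ of codimension $5$ such that
\begin{enumerate}[(i)]
\item $\PP(\Pi)$ does not meet $\cal E_\Q$, and $\cal V'=\cal V\cap\PP(\Pi)$ is smooth;
\item $\cal V'$ meets $\Omega$, and has an admissible point for every $p\in\cal S$;
\item for $p\notin\cal S$, some $p$-integral vector in $\Pi$ gives unit values to all $L_j$.
\end{enumerate}
We select a basis $\B v_1,\dots,\B v_{n-5}$ of $\Pi$ by weak approximation. Property (i) is a non-empty Zariski open condition. By the implicit function theorem, (ii) is guaranteed by non-empty open conditions at $\infty$ and at the primes in $\cal S$. We first choose a general $\B v_1$ compatible with these conditions. It verifies (iii) for all but finitely many $p$. We then choose the other vectors, requiring $\B v_2$ to verify (iii) at the remaining primes.

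For $p\notin\cal S$, the reduction of $\cal V'$ is a cubic hypersurface of dimension $n-7$ whose singular locus has dimension at most $4$. It is therefore geometrically integral, and by (iii) no $L_j$ vanishes on it. The Lang--Weil estimate and Hensel's lemma now show that $\cal V'$ has an admissible point for these primes too.

Let $\cal S'$ be the union of $\cal S$ with the finite set of primes modulo which $\PP(\Pi)$ meets $\cal E$. Smooth cubic hypersurfaces of dimension at least $15$ satisfy weak approximation \cite[Corollary 1]{Sk}. Hence there is a primitive vector $\B x\in\Z^n$ on $\cal V'$ that lies in $\Omega$ and is admissible for all $p\in\cal S'$.

Choose $E$ so that $\B x$ and $E\cap\Z^n$ generate the lattice of integer points in the tangent hyperplane. Let $\Sigma$ be a finite non-empty set of primes, disjoint from $\cal S'$, that contains all prime divisors of $L_1(\B x)\cdots L_t(\B x)$. For $p\in\Sigma$ the reduction of $\B x$ is not on $\cal E$. Thus Lemma~\ref{l:integral} applies over $\F_p$, and those $L_j$ with $p\mid L_j(\B x)$ do not vanish identically on $E$ modulo $p$. By the Lang--Weil estimate and Hensel's lemma, $\cal Z_{\B x}$ has a primitive $p$-adic point at which these $L_j$ are units. Lemma~\ref{l:approx} then gives a primitive vector $\B y\in E\cap\Z^n$ on $\cal Z_{\B x}$ with
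\begin{equation}\label{eq:coprime}
\gcd(L_j(\B x),L_j(\B y))=1\qquad(1\le j\le t).
\end{equation}
Since $\B x\in\cal U$, the linear forms $L_i(\B x)L_j-L_j(\B x)L_i$ with $i\ne j$ are not zero on $E$. By Lemma~\ref{l:integral}, their zeros are nowhere dense in $\cal Z_{\B x}(\Q_p)$. We may therefore also arrange that none of them vanishes at $\B y$.

Now $F(a\B x+b\B y)$ vanishes identically, and the binary linear forms
\[
\psi_j(a,b)=\operatorname{sgn}(L_j(\B x))\,L_j(a\B x+b\B y)
\]
are pairwise non-proportional and positive at $(1,0)$. Their product has no fixed prime divisor. For $p\notin\Sigma$ this is seen at $(a,b)=(1,0)$. For $p\in\Sigma$, each $\psi_j$ has just one zero in $\PP^1(\F_p)$ by \eqref{eq:coprime}, and $p>t$.

Under these conditions, the theorem of Green, Tao and Ziegler \cite{GT,GT2,GTZ} on linear equations in primes provides, for all large $Z$, at least $\delta Z^2(\log Z)^{-t}$ pairs $(a,b)\in[-Z,Z]^2$ at which every $\psi_j$ is prime, where $\delta>0$ is fixed. Such pairs are Zariski dense in the plane. Hence the Zariski closure of the set of zeros described in Theorem~\ref{t:lines} contains every multiple of $\B x$. As $\Omega$ may be replaced by any of its non-empty open subsets, the points $\B x$ so obtained are Zariski dense in $\cal V$. This completes the proof of Theorem~\ref{t:lines}.

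\begin{thebibliography}{99}

\bibitem{Bir} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. Ser. A \textbf{265} (1961/62), 245--263.

\bibitem{BGS} J. Bourgain, A. Gamburd and P. Sarnak, \emph{Affine linear sieve, expanders, and sum-product}, Invent. Math. \textbf{179} (2010), 559--644.

\bibitem{BD} J. Brandes and R. Dietmann, \emph{Rational lines on cubic hypersurfaces}, arXiv:1809.08041.

\bibitem{BCR} T. Browning, S. Chan and N. Rome, \emph{Rational lines on pairs of quadrics and cubic hypersurfaces}, arXiv:2611.17764.

\bibitem{BHB} T. D. Browning and D. R. Heath-Brown, \emph{Integral points on cubic hypersurfaces}, Analytic number theory: essays in honour of Klaus Roth, Cambridge Univ. Press, 2009, 75--90.

\bibitem{BDLW} J. Br\"udern, R. Dietmann, J. Liu and T. D. Wooley, \emph{A Birch--Goldbach theorem}, Arch. Math. \textbf{94} (2010), 53--58.

\bibitem{CM} B. Cook and \'A. Magyar, \emph{Diophantine equations in the primes}, Invent. Math. \textbf{198} (2014), 701--737.

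\bibitem{Dav} H. Davenport, \emph{Analytic methods for Diophantine equations and Diophantine inequalities}, 2nd ed., Cambridge Univ. Press, 2005.

\bibitem{GT} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. \textbf{171} (2010), 1753--1850.

\bibitem{GT2} B. Green and T. Tao, \emph{The M\"obius function is strongly orthogonal to nilsequences}, Ann. of Math. \textbf{175} (2012), 541--566.

\bibitem{GTZ} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. \textbf{176} (2012), 1231--1372.

\bibitem{HM} A. W. Harrow and A. Montanaro, \emph{Testing product states, quantum Merlin--Arthur games and tensor optimization}, J. ACM \textbf{60} (2013), Art. 3.

\bibitem{HB} D. R. Heath-Brown, \emph{Cubic forms in ten variables}, Proc. London Math. Soc. \textbf{47} (1983), 225--257.

\bibitem{Hua} L.-K. Hua, \emph{Additive theory of prime numbers}, Amer. Math. Soc., 1965.

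\bibitem{LZ} J. Liu and L. Zhao, \emph{On forms in prime variables}, Trans. Amer. Math. Soc. \textbf{376} (2023), 8621--8656.

\bibitem{RS} O. Regev and N. Stephens-Davidowitz, \emph{An inequality for Gaussians on lattices}, SIAM J. Discrete Math. \textbf{31} (2017), 749--757.

\bibitem{RM} S. L. Rydin Myerson, \emph{Quadratic forms and systems of forms in many variables}, Invent. Math. \textbf{213} (2018), 205--235.

\bibitem{Sk} C. M. Skinner, \emph{Forms over number fields and weak approximation}, Compositio Math. \textbf{106} (1997), 11--29.

\bibitem{W} T. D. Wooley, \emph{Linear spaces on cubic hypersurfaces, and pairs of homogeneous cubic equations}, Bull. London Math. Soc. \textbf{29} (1997), 556--562.

\bibitem{Yam} S. Yamagishi, \emph{Diophantine equations in primes: density of prime points on affine hypersurfaces}, Duke Math. J. \textbf{171} (2022), 831--884.

\bibitem{Zhao} L. Zhao, \emph{The quadratic form in nine prime variables}, Nagoya Math. J. \textbf{223} (2016), 21--65.

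\end{thebibliography}

\end{document}
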